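\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{main}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}
\newcommand{\bd}{\mathbf d}
\newcommand{\be}{\mathbf e}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\dist}{\mathrm{dist}}

\title[Wandering domains without Lyapunov exponents]{Wandering domains without Lyapunov exponents in the smooth and analytic Newhouse domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37C05, 37C29, 37C40, 37F80}
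\keywords{Lyapunov exponent; homoclinic tangency; Newhouse domain; wandering domain; H\'enon map}

\begin{document}

\begin{abstract}
We prove that, for every $r\in\{2,3,\dots,\infty,\omega\}$, a dense set of diffeomorphisms in the Newhouse domain of a closed surface have a wandering open set on which no nonzero tangent vector has a Lyapunov exponent. This removes two restrictions, finite smoothness and a cone of vectors, from a theorem of Kiriki, Li, Nakano and Soma. The phenomenon already occurs in four-parameter unfoldings of homoclinic tangencies, and in the family of real H\'enon maps of degree four. As a by-product we obtain polynomial automorphisms of $\mathbb C^2$ of degree four with a wandering Fatou component, which answers a question of Berger and Biebler. For $r\le\infty$ we also treat sectionally dissipative tangencies in any dimension.
\end{abstract}

\maketitle

\section{Introduction}

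Newhouse \cite{N} discovered that next to every homoclinic tangency of a surface diffeomorphism there are open sets of diffeomorphisms in which tangencies persist. Such systems can resist statistical description: time averages may diverge on open sets of initial points \cite{CV,KS,BB}. We study the same kind of failure for Lyapunov exponents. As in \cite{KLNS26}, the \emph{Newhouse domain} is the open set of diffeomorphisms with a basic set that has a robust homoclinic tangency and contains a dissipative (that is, area contracting) saddle.

Call a nonempty connected open set $U$ a \emph{totally irregular domain} of $f$ if the sets $f^n(U)$, $n\ge0$, are pairwise disjoint, their diameters tend to zero, and there is $\delta>0$ such that
\begin{equation}\label{eq:osc}
\limsup_{n\to\infty}\frac{\log\|Df^n(x)v\|}{n}-\liminf_{n\to\infty}\frac{\log\|Df^n(x)v\|}{n}\ge\delta
\end{equation}
for all $x\in U$ and \emph{all} nonzero $v\in T_xM$, and also with $\|Df^n(x)\|$ in place of $\|Df^n(x)v\|$.

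\begin{main}\label{thm:1}
Let $M$ be a closed surface and $r\in\{2,3,\dots,\infty,\omega\}$. The diffeomorphisms with a totally irregular domain are dense in the Newhouse domain of $\Diff^r(M)$.\footnote{For $r=\omega$, the surface is analytic and convergence is uniform on a complex neighborhood of it. For non-integer $r>2$ the proof gives the same statement within the $C^r$-closure of the smooth diffeomorphisms.}
\end{main}

Kiriki, Li, Nakano and Soma \cite{KLNS26} proved the non-existence of the exponent for finite $r$ and for $v$ in a certain open cone. In their earlier work \cite{KLNS22} on the Colli--Vargas model, they stated the cases $r=\infty,\omega$ as an expectation, and explained why their method does not reach all vectors. Theorem~\ref{thm:1} settles both points. Open sets on which every vector is irregular were previously known for a special figure-eight attractor \cite{KLNS22}, following Ott and Yorke \cite{OY}. Some dissipation is necessary, since for area preserving maps the exponents exist almost everywhere by the Oseledets theorem.

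We deduce Theorem~\ref{thm:1} from a statement in which only four parameters may be adjusted. Independent unfolding is defined in Section~\ref{s:abstract}.

\begin{main}\label{thm:2}
Let $(f_p)_{p\in\R^4}$ be a $C^\infty$ family of surface diffeomorphisms. Suppose that a dissipative saddle of $f_0$ has four quadratic homoclinic tangencies which the family unfolds independently. Then there is an open set $\mathcal O\subset\R^4$ with $0\in\overline{\mathcal O}$ such that $f_p$ has a totally irregular domain for a dense set of $p\in\mathcal O$.
\end{main}

Berger and Biebler \cite{BB} constructed wandering domains with divergent time averages in five-parameter families, and hence in the $C^\infty$ and $C^\omega$ Newhouse domains. Theorem~\ref{thm:2} lowers the number of parameters even as a statement about wandering domains alone.

In the smooth category we can also leave dimension two. A saddle is \emph{sectionally dissipative} if it has exactly one unstable multiplier and the product of any two multipliers has modulus less than one.

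\begin{main}\label{thm:3}
Let $M$ be a closed manifold of dimension $d\ge2$ and $r\in\{1,2,\dots,\infty\}$. If $f\in\Diff^r(M)$ has a homoclinic tangency of a sectionally dissipative saddle, then $f$ is a $C^r$ limit of $C^\infty$ diffeomorphisms with a totally irregular domain. If $d=2$, one can arrange in addition that all time averages converge on this domain.
\end{main}

For divergent time averages in higher dimensions, see Barrientos \cite{Ba}. When $d\ge3$, our proof uses a theorem from the preprint of Mints and Turaev \cite{MT}.

The outline of the construction is known. The idea of chaining tangential returns and trapping a sequence of thin rectangles comes from \cite{CV,KS}. The cyclic use of finitely many tangencies with geometrically growing return times comes from \cite{BB}. We add two arguments. First, we do not compute products of Jacobian matrices as in \cite{KLNS22,KLNS26}. We show that a vector with an exponent would be contracted at the stable rate nearly all the time, and that the determinant forbids this. The argument treats all vectors at once. Second, we choose each new tangency exponentially close to the one used four steps earlier. The two then unfold in almost the same way, so that no fifth parameter is needed to hold the new one in place.

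Our last result concerns H\'enon maps themselves, rather than their $C^r$ perturbations as in \cite{KLNS26}. Let
\[
H_p(x,y)=(x^4+a_2x^2+a_1x+a_0+by,\ x),\qquad p=(a_0,a_1,a_2,b).
\]

\begin{cor}\label{cor:henon}
There is an open set $\mathcal O\subset\R^4\setminus\{b=0\}$ with $(2,0,-4,0)\in\overline{\mathcal O}$ such that, for a dense set of $p\in\mathcal O$, the map $H_p$ has a totally irregular domain in $\R^2$. This domain lies in a wandering Fatou component of $H_p:\mathbb C^2\to\mathbb C^2$.
\end{cor}

Berger and Biebler found wandering Fatou components in degrees six and five, and asked in the introduction of \cite{BB} whether degree at most four is possible. The corollary answers this affirmatively. We do not decide the quadratic and cubic cases; see Remark~\ref{rmk:four}.

\section{Total irregularity in an abstract setting}\label{s:abstract}

From now on $f$ is a $C^\infty$ diffeomorphism of a Riemannian manifold $M$ of dimension $d\ge2$. The letters $C,c,\kappa$ denote positive constants, which may change from line to line.

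\begin{dfn}
A \emph{tangential chain} of $f$ consists of orbit segments $\zeta_k,\dots,f^{n_k}(\zeta_k)$ ($k\ge1$, $n_k\ge1$) in a fixed compact set, splittings $T_{\zeta_k}M=E^u_k\oplus E^s_k$ with $\dim E^u_k=1$, and positive numbers $\rho_k\to0$, subject to the following conditions. We write $E^{u,s}_{k,n}=Df^n(E^{u,s}_k)$ and $\mu_{k,n}=\|Df^n|E^u_k\|$.
\begin{itemize}
\item[{\bf UH}] (Uniformly hyperbolic segments) The angles between $E^u_{k,n}$ and $E^s_{k,n}$ are bounded below. There are numbers $\lambda_{k,n}>0$ with $\lambda_{k,0}=1$ such that, for $0\le m\le n\le n_k$,
\[
\|Df^{n-m}|E^s_{k,m}\|\le C\frac{\lambda_{k,n}}{\lambda_{k,m}},\qquad
\max\Big\{\frac{\lambda_{k,n}}{\lambda_{k,m}},\frac{\mu_{k,m}}{\mu_{k,n}}\Big\}\le Ce^{-\kappa(n-m)}.
\]
\item[{\bf TR}] (Tangential returns) We have $\dist(f^{n_k}(\zeta_k),\zeta_{k+1})=o(\rho_{k+1}^2)$. After parallel transport, the line $E^u_{k,n_k}$ makes an angle $O(\rho_{k+1})$ with $E^s_{k+1}$.
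\item[{\bf CS}] (Compatible scales) $\mu_{k,n_k}\rho_k^2=o(\rho_{k+1})$ and $\lambda_{k,n_k}\rho_k=o(\rho_{k+1}^2)$.
\item[{\bf EG}] (Exponential growth) $n_k\ge c(n_1+\dots+n_{k-1})$.
\end{itemize}
\end{dfn}

We need some terminology on surfaces. A \emph{horseshoe} is a basic set that is a Cantor set. It is \emph{thick} if it contains horseshoes $\Lambda^s,\Lambda^u$ whose local thicknesses \cite[Chapter 4]{PT} satisfy $\tau^s(\Lambda^s)\tau^u(\Lambda^u)>1$. A horseshoe or a saddle is \emph{strongly dissipative} if the exponents of each of its invariant measures satisfy $\chi^s+20\chi^u<0$. Both properties are $C^2$-open.

Consider a quadratic tangency between an unstable and a stable arc of a basic set of $f_0$. Write the continuations of the arcs for $f_p$ as graphs. The critical value of their difference is the \emph{splitting function}, and its differential at $p=0$ is well defined up to a nonzero factor. The family \emph{unfolds} the tangency if this differential is nonzero. It unfolds several tangencies \emph{independently} if the differentials are linearly independent.

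\begin{thm}\label{thm:exist}
Let $(f_p)_{p\in\R^4}$ be a $C^\infty$ family of surface diffeomorphisms. Suppose that $f_0$ has a thick, strongly dissipative horseshoe with four quadratic tangencies that are unfolded independently. Then $0$ lies in the closure of an open set of parameters in which the maps with a tangential chain are dense.
\end{thm}

\begin{thm}\label{thm:crit}
Suppose that $f$ has a tangential chain and that one of the following holds.
\begin{itemize}
\item[(a)] $d=2$.
\item[(b)] There are periodic orbits $P,Q$ with no common Lyapunov exponent, and $c>0$, such that the $k$th segment stays $o(1)$-close to each of them during $\lfloor cn_k\rfloor$ consecutive iterates.
\end{itemize}
Then $f$ has a totally irregular domain, whose orbits are asymptotic to the chain.
\end{thm}

Theorem~\ref{thm:exist} is proved in Section~\ref{s:chain}, and Theorem~\ref{thm:crit} in Sections~\ref{s:rect} and~\ref{s:osc}. In the rest of this section we derive Theorems~\ref{thm:1} and~\ref{thm:2} from them.

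\subsection{Known results on tangencies}

\begin{thm}[Newhouse \cite{N}, Robinson \cite{R}, Palis--Takens \cite{PT}]\label{thm:N}
Let a $C^\infty$ one-parameter family $(f_t)$ of surface diffeomorphisms unfold, at $t=0$, a quadratic homoclinic tangency of a dissipative saddle $P$. Let $W$ be a neighborhood of the closure of the orbit of tangency. Then, for some $t$ arbitrarily close to $0$, the map $f_t$ has a thick horseshoe $\Lambda\subset W$ that contains the continuation of $P$ and has a quadratic tangency unfolded by the family. One can choose $\Lambda$ to contain a strongly dissipative saddle.
\end{thm}

This is the form given by the construction in \cite[\S\S6.3--6.5]{PT}; see also \cite[\S3]{KS} and \cite[Appendix A]{BdS}. There $\Lambda^s$ contains $P$, while $\Lambda^u$ is homoclinically related to $\Lambda^s$ and belongs to a renormalized return map arbitrarily close to $(x,y)\mapsto(y,y^2-2)$. That map has bounded derivative and arbitrarily small Jacobian, which gives the last sentence of the theorem. The renormalization does not require linearizing coordinates \cite{GST08}.

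\begin{thm}[\cite{GTS07} for $d=2$; {\cite[Theorem 1]{MT}} in general]\label{thm:G}
Let $r\in\{\infty,\omega\}$, and let $f\in\Diff^r(M)$ have a saddle $P$ with a homoclinic tangency. Every neighborhood of $f$ contains a diffeomorphism for which the continuation of $P$ has infinitely many orbits of homoclinic tangency of each order $n\ge1$. Order one means quadratic.
\end{thm}

We also use a consequence of the inclination lemma. If a saddle $Q$ is homoclinically related to a basic set, then the stable and unstable arcs of the basic set are $C^3$ limits of those of $Q$, jointly with the parameter. By the implicit function theorem, independently unfolded quadratic tangencies of such basic sets therefore yield equally many independently unfolded quadratic homoclinic tangencies of $Q$, at an arbitrarily close parameter. We call this \emph{transferring} the tangencies to $Q$.

\subsection{Reduction to thick, strongly dissipative horseshoes}

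\begin{proof}[Proof of Theorem~\ref{thm:2}]
By Theorems~\ref{thm:exist} and~\ref{thm:crit}(a), it suffices to verify the hypothesis of Theorem~\ref{thm:exist} at parameters arbitrarily close to $0$.

Let $P$ be the saddle. The last three tangencies persist along a curve of parameters, and this curve unfolds the first one. Apply Theorem~\ref{thm:N} along the curve. We obtain a strongly dissipative saddle $Q$, homoclinically related to $P$, and we transfer the new tangency to $Q$ without leaving the curve.

Apply Theorem~\ref{thm:N} along the curve again, now to $Q$ and with a small $W$. The closure of an orbit homoclinic to $Q$ carries only one invariant measure. Hence all invariant measures of the resulting thick horseshoe $\Lambda\ni Q$ are close to the periodic measure of $Q$. Since $\chi^s+20\chi^u=\int\log|\det Df|+19\chi^u$ is upper semicontinuous in the measure and the map, $\Lambda$ is strongly dissipative.

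The tangency of $\Lambda$ is unfolded along the curve, so it is independent of the three tangencies of $P$. Transferring all four to $Q$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Smooth maps are dense when $r$ is finite, so we may take $f$ of class $C^\infty$ or $C^\omega$ and work in that topology. Embed $M$ in a Euclidean space, analytically if $r=\omega$, and let $\pi$ be the normal retraction onto $M$. We use families
\[
f_p=\pi\circ\Big(f+\sum_ip_iY_i\Big),
\]
where the $Y_i$ map $M$ to the Euclidean space.

Let $q_1,\dots,q_j$ be tangency points of a basic set that lie on different orbits. A small neighborhood of $f^{-1}(q_l)$ meets the closure of these orbits only at $f^{-1}(q_l)$. Using smooth $Y_i$ supported in such neighborhoods, we can make the $2$-jets at $q_1,\dots,q_j$ of the differences between the unstable and stable arcs depend submersively on $p$. This property survives when the $Y_i$ are replaced by nearby polynomial maps, as in \cite{BT}. Then $p\mapsto f_p$ is continuous into $\Diff^r(M)$, also for $r=\omega$.

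Let $f$ be in the Newhouse domain. With such a family we make a tangency of the basic set quadratic and unfolded, and we transfer it to the dissipative saddle. By Theorem~\ref{thm:G}, a further perturbation produces four orbits of quadratic homoclinic tangency. A family as above unfolds them independently, and Theorem~\ref{thm:2} applies.
\end{proof}

\section{Construction of tangential chains}\label{s:chain}

We prove Theorem~\ref{thm:exist}. Let $\Lambda$ be the given horseshoe of $f_0$. The parameter ranges over a small ball $\cB$ around $0$, which we shrink finitely many times.

\subsection{Coordinates}

After averaging the metric along orbits, the stable and unstable rates $\lambda(z)<1<\mu(z)$ satisfy $\lambda(z)\mu(z)^{20}<1$ on $\Lambda$. It follows that the stable bundle extends to an $f_p$-invariant line field near $\Lambda$, of class $C^{10}$ in $(z,p)$. Indeed, describe lines by their slopes with respect to a smooth approximation of the hyperbolic splitting. Let $\Gamma$ be the pull-back action of $Df_p$ on small slopes, and let $\psi$ be a cut-off function equal to $1$ near $\Lambda$. The equation $s(z,p)=\psi(z)\Gamma(z,p,s(f_p(z),p))$ has a $C^{10}$ solution by the $C^r$ section theorem \cite{HPS}, because $(\lambda/\mu)\mu^{10}<1$.

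Take a fine Markov partition \cite[Appendix 2]{PT}, enlarge its rectangles slightly, and use coordinates in which this line field is vertical. We obtain disjoint rectangles $\Pi_a\cong[-1,1]^2$, indexed by a finite alphabet, whose coordinates are $C^{10}$ jointly with $p$. For each admissible word $w=a_0\cdots a_n$, of length $|w|=n$, the points that visit $\Pi_{a_0},\dots,\Pi_{a_n}$ in turn form a vertical strip on which
\[
f_p^n(\xi_w(x,p),y)=(x,B_w(x,y,p)),\qquad (x,y)\in[-1,1]^2.
\]
This is the implicit representation of \cite{PY}. By hyperbolicity, $|\partial_x\xi_w|$ and $|\partial_yB_w|$ are at most $Ce^{-\kappa n}$. Put
\[
\cE(w)=-\log|\partial_x\xi_w(0,0)|,\qquad \cS(w)=-\log|\partial_yB_w(0,0,0)|.
\]
Juxtaposed words share their common letter. We write $w*w'$ when $w$ and $w'$ are joined by a connecting word, fixed once for each pair of letters.

\begin{lem}\label{lem:est}
If $\cB$ is small, the following hold uniformly in $w$, with norms taken in $(x,y,p)$.
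\begin{itemize}
\item[(1)] The maps $\xi_w$ and $B_w$ are bounded in $C^4$. The functions $\log|\partial_x\xi_w|$ and $\log|\partial_yB_w|$ are uniformly Lipschitz in $(x,y)$.
\item[(2)] Up to bounded errors, $\cE$ and $\cS$ are additive under $*$ and comparable to $|w|$. Moreover $\cS(w)\ge20\cE(w)-C$.
\item[(3)] We have $|\partial_x\xi_w|\ge C^{-1}e^{-1.001\cE(w)}$ and $\|\partial_x\xi_w\|_{C^2}\le Ce^{-0.999\cE(w)}$. The same holds for $\partial_yB_w$ with $\cS(w)$ in place of $\cE(w)$.
\end{itemize}
\end{lem}

\begin{proof}
Regard the $i$th point $(x_i,y_i)$ of the orbit as a function of $(x,y,p)$. Then
\[
x_i=\xi_{a_ia_{i+1}}(x_{i+1},p),\qquad y_{i+1}=B_{a_ia_{i+1}}(x_{i+1},y_i,p).
\]
Each derivative of $x_i$ satisfies a linear recursion that contracts as $i$ decreases, with an inhomogeneous term involving only lower derivatives. By induction, the derivatives up to order four are bounded. The same argument, with $i$ increasing, then applies to $y_i$. It also gives $\partial_xx_i,\partial_xy_i=O(e^{-\kappa(n-i)})$ and $\partial_yy_i=O(e^{-\kappa i})$.

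Each of $\log|\partial_x\xi_w|$ and $\log|\partial_yB_w|$ is a sum of $n$ fixed functions of $(x_{i+1},y_i,p)$. Hence it is uniformly Lipschitz in $(x,y)$, and its $C^2$ norm is $O(n)$. This proves (1). By (1), $e^{\cE(w)}$ and $e^{-\cS(w)}$ are comparable to the expansion and the contraction along any orbit of $\Lambda$ with itinerary $w$, which gives (2). Finally, the two logarithms differ from $-\cE(w)$ and $-\cS(w)$ by $O(1+n|p|)$, so (3) holds when $\cB$ is small.
\end{proof}

A \emph{past} $\ba=\cdots a_{-1}a_0$ determines a local unstable leaf $y=\phi_\ba(x,p)$ in $\Pi_{a_0}$. A \emph{future} $\bb=b_0b_1\cdots$ determines a local stable leaf $x=\xi_\bb(p)$ in $\Pi_{b_0}$. They satisfy
\begin{equation}\label{eq:leaves}
\phi_{\bc u}(x,p)=B_u\big(x,\phi_\bc(\xi_u(x,p),p),p\big),\qquad \xi_{v\bd}(p)=\xi_v(\xi_\bd(p),p).
\end{equation}
They are bounded in $C^3$ and depend continuously on $\ba$ and $\bb$ in that norm. We write $[u]\times[v]$ for the set of pairs $(\ba,\bb)$ in which $\ba$ ends with $u$ and $\bb$ begins with $v$.

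\subsection{Splitting functions and linking}

Fix one of the four tangencies. Its orbit contains a point $q$, interior to a rectangle and on a leaf $\phi_{\ba^0}$, such that an iterate $f_0^m(q)$ is interior to a rectangle and on a leaf $\xi_{\bb^0}$. Write $f_p^m=(X,Y)$ near $q$. For $(\ba,\bb,p)$ near $(\ba^0,\bb^0,0)$, the function $x\mapsto X(x,\phi_\ba(x,p),p)$ has a unique critical point $c(\ba,p)$ near the abscissa of $q$, and it is nondegenerate. Let $V(\ba,p)$ be the critical value. The splitting function is
\[
\Delta(\ba,\bb,p)=V(\ba,p)-\xi_\bb(p).
\]

If $\ba$ and $\ba'$ both end with $u$, then \eqref{eq:leaves} and Lemma~\ref{lem:est}(3) give $\|\phi_\ba-\phi_{\ba'}\|_{C^1}\le Ce^{-0.999\cS(u)}$. The critical points differ by at most a constant times this quantity. Since $\partial_pV$ is the partial derivative in $p$ of $X(x,\phi_\ba(x,p),p)$ at the critical point, we get
\begin{equation}\label{eq:V}
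\|V(\ba,\cdot)-V(\ba',\cdot)\|_{C^1}\le Ce^{-0.999\cS(u)}.
\end{equation}
Similarly, if $\bb$ and $w$ both begin with $v$, and $\gamma:\cB\to[-1,1]$ has bounded $C^1$ norm, then
\begin{equation}\label{eq:xi}
\|\xi_\bb-\xi_w(\gamma(\cdot),\cdot)\|_{C^1}\le Ce^{-0.999\cE(v)}.
\end{equation}

The next lemma is a local form of Newhouse's gap lemma \cite[\S4.2]{PT}. The gap lemma says that two Cantor sets in $\R$ intersect if the product of their thicknesses exceeds one and neither lies in a component of the complement of the other.

\begin{lem}[Linking]\label{lem:link}
There are a past $\ba^*$, a future $\bb^*$ and a constant $C_0$ with the following property. Suppose that $[u]\times[v]\times\{p\}$ is close enough to $(\ba^0,\bb^0,0)$ and that
\begin{equation}\label{eq:link}
|\Delta(\ba^**u,\,v*\bb^*,\,p)|\le C_0^{-1}\min\{e^{-1.001\cS(u)},e^{-1.001\cE(v)}\}.
\end{equation}
Then $\Delta(\ba,\bb,p)=0$ for some $(\ba,\bb)\in[u]\times[v]$.
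\end{lem}

\begin{proof}
We omit $p$ from the notation. Call a map between subsets of $\R$ \emph{$\theta$-affine} if the ratio of any two of its difference quotients lies in $[e^{-\theta},e^\theta]$. Such a map changes thickness by a factor of at most $e^\theta$.

We use the thickness of $\Lambda$ and the continuity of thickness \cite[\S4.3]{PT}. They provide $\theta>0$ and a future $\be$ with the following property. There are sets $\mathcal P$ of pasts and $\mathcal F$ of futures, of arbitrarily small diameter, such that the Cantor sets
\[
K^s=\{\phi_\bc(\xi_\be):\bc\in\mathcal P\},\qquad K^u=\{\xi_\bd:\bd\in\mathcal F\}
\]
satisfy $\tau(K^s)\tau(K^u)>e^{2\theta}$ for all small $p$. Choose $\bc^*\in\mathcal P$ and $\bb^*\in\mathcal F$ that do not give end points of the convex hulls. Let $u^*$ be a long initial word of $\be$, and put $\ba^*=\bc^*u^*$ and $w=u^**u$.

By Lemma~\ref{lem:est}, the map $\xi_\bd\mapsto\xi_{v*\bd}$ is $\theta$-affine on $K^u$ when $\mathcal F$ is small. Its difference quotients have modulus at least $C^{-1}e^{-1.001\cE(v)}$. We claim that the same holds for the map $\phi_\bc(\xi_\be)\mapsto V(\bc w)$ on $K^s$, with $\cS(u)$ in place of $\cE(v)$.

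First, $\log|\phi_\bc-\phi_{\bc'}|$ is Lipschitz in $x$, uniformly over distinct pasts with the same last letter. To see this, remove their longest common terminal word $w'$. The two remaining leaves lie in disjoint horizontal strips, so their difference is bounded away from zero. By \eqref{eq:leaves}, $\phi_\bc-\phi_{\bc'}$ is this difference, composed with $\xi_{w'}$ and multiplied by an average of $\partial_yB_{w'}$. Lemma~\ref{lem:est}(1) now gives the Lipschitz bound.

Next, apply the mean value theorem to the critical value along the segment joining $\phi_{\bc'w}$ to $\phi_{\bc w}$, and then to $B_w$. This gives
\[
V(\bc w)-V(\bc'w)=\partial_yX(x,y)\cdot\partial_yB_w(x,y')\cdot(\phi_\bc-\phi_{\bc'})(\xi_w(x)),
\]
where $(x,y)$ is near $q$, and $y'$ lies between the values of $\phi_\bc$ and $\phi_{\bc'}$ at $\xi_w(x)$. The first factor is close to $\partial_yX(q)$, which is nonzero because the kernel of $dX(q)$ is not vertical. The second varies by a factor close to one, since $(x,y')$ ranges over a small set. The third is $(\phi_\bc-\phi_{\bc'})(\xi_\be)$ up to a factor close to one, since $\xi_w(x)$ and $\xi_\be$ both lie in the short image of $\xi_{u^*}$. This proves the claim.

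The two image sets thus have thickness product greater than one. They contain the points $V(\ba^**u)$ and $\xi_{v*\bb^*}$, respectively. If $C_0$ is large, the distance from each point to the ends of the hull of its own set exceeds the right side of \eqref{eq:link}. So each point is interior to the hull of the other set, and the gap lemma applies.
\end{proof}

We index the four tangencies by the integers modulo $4$, and write $c_k,V_k,\Delta_k,m_k$ accordingly. Restrict the pairs to small neighborhoods of the four given ones. By independence, the derivative in $p$ of $(\Delta_1,\dots,\Delta_4)$ is then uniformly close to a fixed invertible matrix. The inverse function theorem gives the following.
\begin{itemize}
\item[(I)] If $G:\cB\to\R^4$ is $C^1$-close to such a map, and $|p|$ and $|G(p)|$ are small, then $G$ has a zero within $C|G(p)|$ of $p$.
\end{itemize}

Let $u_i,v_i$ be long terminal and initial words of the four given pairs. By (I), the four functions $\Delta_i(\ba^**u_i,v_i*\bb^*,\cdot)$ have a common zero close to $0$. By Lemma~\ref{lem:link}, the hypothesis of Theorem~\ref{thm:exist} holds again at every parameter near this zero. It therefore suffices to find \emph{one} parameter with a tangential chain arbitrarily close to $0$.

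\subsection{Selection of the parameter}

Put
\[
\beta=11/8,\qquad t_k=\beta^kT\quad(k\ge-3),
\]
where $T$ is large. The constants below do not depend on $T$. We will use
\begin{equation}\label{eq:num}
0.99(\beta^4-\beta^3)<0.97,\qquad 0.99\beta^4>3.53.
\end{equation}

We shall choose a pair $(\ba_k,\bb_k)$ for each $k\ge-3$. These pairs determine the following objects.
\begin{itemize}
\item $u_k$ is the shortest terminal word of $\ba_k$ with $\cS(u_k)\ge t_k$, and $v_k$ is the shortest initial word of $\bb_k$ with $\cE(v_k)\ge t_k$.
\item $\hat\ba_k=\ba^**u_k$ and $\hat\bb_k=v_k*\bb^*$. The words $\hat u_k,\hat v_k$ are obtained from them in the same way, with $1.01t_k$ in place of $t_k$.
\item $w_k=\hat v_k*\hat u_{k+1}$, and $\ba'_{k+1}$ is any past that ends with $w_k$.
\end{itemize}
The word $w_k$ will be the itinerary between the $k$th and the $(k+1)$st fold. For $k\ge1$ define
\[
G_k(p)=V_k(\ba'_k,p)-\xi_{w_k}\big(c_{k+1}(\ba'_{k+1},p),p\big).
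\]
This function depends only on the pairs with indices $k-1,k,k+1$. It vanishes when the $k$th critical value is carried along $w_k$ to the abscissa of the next critical point. For $-3\le k\le0$ put $G_k=\Delta_k(\hat\ba_k,\hat\bb_k,\cdot)$.

By \eqref{eq:V} and \eqref{eq:xi},
\begin{equation}\label{eq:G}
\|G_k-\Delta_k(\ba,\bb,\cdot)\|_{C^1}\le Ce^{-0.999t_k}\qquad\text{for all }(\ba,\bb)\in[u_k]\times[v_k].
\end{equation}
Applied to $\hat u_k$ and $\hat v_k$, the same estimates give $|G_k-\Delta_k(\hat\ba_k,\hat\bb_k,\cdot)|\le Ce^{-1.008t_k}$. Since $\cS(u_k)$ and $\cE(v_k)$ are $t_k+O(1)$, Lemma~\ref{lem:link} yields the following for large $T$.
\begin{itemize}
\item[(L)] If $G_k(p)=0$, then $\Delta_k(\ba,\bb,p)=0$ for some $(\ba,\bb)\in[u_k]\times[v_k]$.
\end{itemize}

\begin{lem}\label{lem:select}
For large $T$ there are pairs $(\ba_k,\bb_k)$ and a parameter $p_\infty$ such that $|G_k(p_\infty)|\le Ce^{-3.53t_k}$ for all $k\ge1$. Moreover $p_\infty\to0$ as $T\to\infty$.
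\end{lem}

\begin{proof}
At stage $k\ge0$ we will have chosen the pairs up to index $k+1$ and a parameter $p_k$ such that
\begin{equation}\label{eq:ind}
G_{k-3}(p_k)=\dots=G_k(p_k)=0,\qquad |\Delta_{k+1}(\ba_{k+1},\bb_{k+1},p_k)|\le e^{-0.99t_{k+1}}.
\end{equation}

For indices $-3,\dots,0$ take the four given pairs. By \eqref{eq:G} and (I), the functions $G_{-3},\dots,G_0$ have a common zero $p_0$ with $|p_0|\le Ce^{-0.999t_{-3}}$. Apply (L) to $G_{-3}$ to get a pair $(\ba_1,\bb_1)$ with $\Delta_1(\ba_1,\bb_1,p_0)=0$. This is stage $0$.

Assume \eqref{eq:ind}. Since $G_{k-2}(p_k)=0$ and $\Delta_{k+2}=\Delta_{k-2}$, property (L) gives a pair
\[
(\ba_{k+2},\bb_{k+2})\in[u_{k-2}]\times[v_{k-2}]\quad\text{with}\quad\Delta_{k+2}(\ba_{k+2},\bb_{k+2},p_k)=0.
\]
Now $G_{k+1}$ is defined, and $|G_{k+1}(p_k)|\le Ce^{-0.99t_{k+1}}$ by \eqref{eq:G} and \eqref{eq:ind}. The indices $k-2,\dots,k+1$ represent all four tangencies. So (I) gives a common zero $p_{k+1}$ of $G_{k-2},\dots,G_{k+1}$ with
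\begin{equation}\label{eq:step}
|p_{k+1}-p_k|\le Ce^{-0.99t_{k+1}}.
\end{equation}
The function $\Delta_{k+2}(\ba_{k+2},\bb_{k+2},\cdot)-G_{k-2}$ vanishes at $p_k$, and by \eqref{eq:G} its derivative is $O(e^{-0.999t_{k-2}})$. Since $G_{k-2}(p_{k+1})=0$, we obtain
\[
|\Delta_{k+2}(\ba_{k+2},\bb_{k+2},p_{k+1})|\le Ce^{-0.999t_{k-2}-0.99t_{k+1}}\le e^{-0.99t_{k+2}},
\]
where the last step uses the first inequality in \eqref{eq:num}. This is stage $k+1$.

The sets $[u_k]\times[v_k]$ are nested in each residue class, so the pairs stay near the given ones. By \eqref{eq:step}, the $p_k$ stay near $0$ and converge to some $p_\infty$. Finally $G_k(p_{k+3})=0$, so
\[
|G_k(p_\infty)|\le C|p_\infty-p_{k+3}|\le Ce^{-0.99t_{k+4}}\le Ce^{-3.53t_k}.\qedhere
\]
\end{proof}

\subsection{The chain}

Let $f=f_{p_\infty}$, and evaluate all functions at $p_\infty$. Abbreviate $c_k=c_k(\ba'_k)$. Let $z_k=(c_k,\phi_{\ba'_k}(c_k))$ be the $k$th critical point, and write $f^{m_k}(z_k)=(V_k,Y_k)$. Define
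\[
\zeta_k=f^{-m_k}(\xi_{w_k}(c_{k+1}),Y_k),\qquad n_k=m_k+|w_k|,\qquad \rho_k=e^{-7t_k/4}.
\]
Let $E^u_k$ and $E^s_k$ be the pull-backs by $f^{m_k}$ of the horizontal and vertical directions, and put $\lambda_{k,n}=\|Df^n|E^s_k\|$.

Along $w_k$ the vertical direction is invariant and uniformly contracted. The images of the horizontal direction have bounded slope and are uniformly expanded. Since the $m_k$ are bounded, {\bf UH} holds. By Lemma~\ref{lem:est}(2),
\[
1.01t_k-C\le\cE(w_k)\le1.01\Big(1+\frac\beta{20}\Big)t_k+C\le1.08t_k+C,\qquad \cS(w_k)\ge20.2t_k-C.
\]
In particular $n_k$ is comparable to $t_k$, which gives {\bf EG}. By Lemma~\ref{lem:est}(3),
\[
\mu_{k,n_k}\rho_k^2\le Ce^{(1.082-3.5)t_k}=Ce^{-2.418t_k},\qquad \lambda_{k,n_k}\le Ce^{-20t_k}.
\]
Since $\rho_{k+1}=e^{-2.40625t_k}$, condition {\bf CS} follows.

It remains to check {\bf TR}. The point $f^{n_k}(\zeta_k)$ lies over $c_{k+1}$ on the graph of $B_{w_k}(\cdot,Y_k)$, and $E^u_{k,n_k}$ is tangent to this graph. The graph is within $Ce^{-20t_k}$ of $\phi_{\ba'_{k+1}}$ in the $C^1$ norm. The tangent line to $\phi_{\ba'_{k+1}}$ at $z_{k+1}$ is the kernel of $dX(z_{k+1})$, whereas $E^s_{k+1}$ is the kernel of $dX(\zeta_{k+1})$. By Lemma~\ref{lem:select},
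\[
\dist(z_{k+1},\zeta_{k+1})\le C|G_{k+1}|\le Ce^{-3.53t_{k+1}}=o(\rho_{k+1}^2).
\]
Hence both the distance and the angle in {\bf TR} are $o(\rho_{k+1}^2)$. This proves Theorem~\ref{thm:exist}.

\begin{remark}\label{rmk:four}
With $j$ parameters and a growth ratio $\beta\in(1,2)$, the same bookkeeping requires $\beta^j(2-\beta)>2$. As observed in \cite{BB}, this has no solution for $j\le3$. So four parameters is the limit of this scheme. We do not claim that the phenomenon is impossible with fewer.
\end{remark}

\section{Rectangle lemma}\label{s:rect}

Let $f$ have a tangential chain, in any dimension. Following \cite{CV,KS}, we consider the rectangles
\[
R_k=\{Z^u+Z^s\in E^u_k\oplus E^s_k:\ |Z^u|\le\rho_k^2,\ |Z^s|\le\rho_k\}.
\]
We identify them with subsets of $M$ by the exponential charts at the points $\zeta_k$.

\begin{lem}\label{lem:rect}
For large $k$ we have $f^{n_k}(R_k)\subset R_{k+1}$, and the derivative of $f^{n_k}$ at any point of $R_k$ also maps $R_k$ into $R_{k+1}$. For $0\le n\le n_k$, the set $f^n(R_k)$ lies within $C(\rho_k+\rho_{k+1})$ of $f^n(\zeta_k)$.
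\end{lem}

\begin{proof}
We drop the index $k$ from $\rho_k$, $\mu_{k,n}$ and $\lambda_{k,n}$. Let $F_n$ represent $f$ in the exponential charts at $f^n(\zeta_k)$ and $f^{n+1}(\zeta_k)$. Given $x_0,\dot x_0\in R_k$, put
\[
x_{n+1}=F_n(x_n),\qquad \dot x_{n+1}=DF_n(x_n)\dot x_n,\qquad \sigma_n=\max\{|x_n|,|\dot x_n|\}.
\]
Let $Z_n$ be either of the two sequences. As long as $\sigma_n$ is small, $|Z_{n+1}-DF_n(0)Z_n|\le C\sigma_n^2$. By {\bf UH} and variation of constants, the components of $Z_n$ satisfy
\[
|Z^u_n|\le\mu_n\rho^2+C_1\sum_{m<n}\frac{\mu_n}{\mu_m}\sigma_m^2,\qquad
|Z^s_n|\le C_1\lambda_n\rho+C_1\sum_{m<n}\frac{\lambda_n}{\lambda_m}\sigma_m^2,
\]
with $C_1\ge1$.

We show by induction that
\begin{equation}\label{eq:boot}
\sigma_n\le2C_1\lambda_n\rho+C_2\mu_n\rho^2
\end{equation}
for a suitable constant $C_2$. Assume this for all $m<n$. By {\bf UH},
\[
\sum_{m<n}\frac{\lambda_m^2}{\mu_m}\le C,\quad \sum_{m<n}\mu_m\le C\mu_n,\quad \sum_{m<n}\lambda_m\le C,\quad \sum_{m<n}\frac{\lambda_n}{\lambda_m}\mu_m^2\le C\mu_n^2.
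\]
Hence, with a constant $C_3\ge1$ that does not depend on $C_2$,
\begin{equation}\label{eq:comp}
\begin{aligned}
|Z^u_n|&\le C_3\mu_n\rho^2+C_3C_2^2(\mu_n\rho^2)^2,\\
|Z^s_n|&\le(C_1+C_3\rho)\lambda_n\rho+C_3C_2^2(\mu_n\rho^2)^2.
\end{aligned}
\end{equation}
Take $C_2=2C_3$. By {\bf UH} and {\bf CS}, $\mu_n\rho^2\le C\mu_{n_k}\rho^2=o(\rho_{k+1})$. So \eqref{eq:comp} implies \eqref{eq:boot} for large $k$. This also proves the last assertion of the lemma.

At $n=n_k$, \eqref{eq:comp} and {\bf CS} give $|Z^u|=o(\rho_{k+1})$ and $|Z^s|=o(\rho_{k+1}^2)$. By {\bf TR}, passing to the chart at $\zeta_{k+1}$ changes $Z$ by $o(\rho_{k+1}^2)$. Again by {\bf TR}, the $E^u_{k+1}$-component of $Z^u$ is $O(\rho_{k+1})|Z^u|=o(\rho_{k+1}^2)$. Thus the new components of $Z$ are $o(\rho_{k+1}^2)$ in $E^u_{k+1}$ and $o(\rho_{k+1})$ in $E^s_{k+1}$.
\end{proof}

Fix a large $k_0$. Let $U$ be the interior of $R_{k_0}$, and put $N_k=n_{k_0}+\dots+n_{k-1}$. By the lemma, orbits in $U$ are asymptotic to the chain, the diameter of $f^n(U)$ tends to zero, and
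\begin{equation}\label{eq:bdd}
\sup_{k\ge k_0}\ \sup_{x\in U}\|Df^{N_k}(x)\|<\infty.
\end{equation}

\begin{lem}\label{lem:wander}
If $x\in U$ and $m\ge1$, the orbits of $x$ and $f^m(x)$ are not asymptotic. In particular the sets $f^n(U)$ are pairwise disjoint.
\end{lem}

\begin{proof}
Let $q$ be an accumulation point of $(\zeta_k)$. It belongs to the $\omega$-limit set of $x$. If the two orbits were asymptotic, then $f^m(q)=q$. By {\bf UH} and {\bf TR}, a limit of unit vectors in $E^u_{k,n_k}$ gives a unit vector at $q$ whose iterates tend to zero in both time directions. The linear automorphism $Df^m(q)$ cannot have such a vector.
\end{proof}

\section{Asymptotic behavior of the derivatives}\label{s:osc}

We complete the proof of Theorem~\ref{thm:crit}. Fix $x\in U$. Let $A$ be either a nonzero vector of $T_xM$ or the identity map of $T_xM$, and put
\[
a_n=\log\|Df^n(x)A\|,\qquad \chi=\liminf_{n\to\infty}a_n/n.
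\]
Let $L>0$ bound $\log\|Df^{\pm1}\|$ near the chain. Then $-L\le\chi\le0$ by \eqref{eq:bdd}. By {\bf EG} there is $\theta\in(0,1)$ with $n_k\ge\theta N_{k+1}$ for $k\ge k_0$, and hence $\sum_{k\le K}N_k\le N_K/\theta$.

Suppose that \eqref{eq:osc} fails for $x$ and $A$. Then
\begin{equation}\label{eq:contra}
|a_n-\chi n|\le\delta n\qquad\text{for all large }n.
\end{equation}
We derive a contradiction for some $\delta>0$ that is independent of $x$ and $A$.

\subsection{Surfaces}

During the times $N_k\le n\le N_{k+1}$, the orbit of $x$ is uniformly close to the $k$th segment. By the cone criterion, this piece of orbit has an invariant splitting $E^u\oplus E^s$ that is uniformly hyperbolic, with some rate $\kappa>0$ and with angles bounded below. Let $a^u_n$ and $a^s_n$ be the logarithms of the norms of the two components of $Df^n(x)A$. Then $|a_n-\max\{a^u_n,a^s_n\}|\le C$. Set
\[
\eta=\min\Big\{\frac\theta2,\frac{\kappa\theta}{4L}\Big\},\qquad \delta=\frac{\kappa\eta}3,\qquad N=N_{k+1},\qquad m=N-\lfloor\eta N\rfloor\ge N_k.
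\]

We first show that the stable component dominates at time $m$. If $a^u_m\ge a^s_m$, then $a_N-a_m\ge\kappa\eta N-C$. But \eqref{eq:contra} and $\chi\le0$ give $a_N-a_m\le2\delta N$. These are incompatible for large $k$. Hence $a_m\le a^s_m+C$, and therefore
\[
a_N\le a_m+L\eta N\le a^s_N+2L\eta N+C.
\]

Let $J_k=\log|\det Df^{n_k}(f^{N_k}(x))|$. Since $E^s$ is a line and $E^u$ is expanded, we have $a^s_N-a^s_{N_k}\le J_k-\kappa n_k+C$. Thus, for large $k$,
\[
a_{N_{k+1}}\le a_{N_k}+J_k-\kappa n_k+2L\eta N_{k+1}+C.
\]
Summing over $k<K$ and using $2L\eta/\theta\le\kappa/2$, we obtain
\[
a_{N_K}\le\log|\det Df^{N_K}(x)|-\frac\kappa2N_K+O(K).
\]
On the other hand, in dimension two,
\[
|\det Df^{N_K}(x)|\cdot\|A\|\le\|Df^{N_K}(x)A\|\cdot\|Df^{N_K}(x)\|.
\]
By \eqref{eq:bdd}, this gives $a_{N_K}\ge\log|\det Df^{N_K}(x)|-O(1)$. Since $K=o(N_K)$, we have a contradiction. This proves case (a).

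\subsection{Two periodic orbits}

In case (b), the number $\chi$ is at a definite distance from all exponents of one of the two orbits, say $Q$. Decomposing into generalized eigenspaces, we find an integer $l$, independent of $\chi$, such that
\[
e^{-2\chi l}\|Df^lv\|^2+e^{2\chi l}\|Df^{-l}v\|^2\ge8\|v\|^2
\]
for all tangent vectors $v$ based near $Q$. Put $b_n=e^{-\chi n}\|Df^n(x)A\|$, using the Hilbert--Schmidt norm if $A$ is the identity. Then $\max\{b_{n-l},b_{n+l}\}\ge2b_n$ whenever $f^n(x)$ is near $Q$.

Start at the middle of the $k$th stay near $Q$. The sequence $b_n$ at least doubles after $l$ steps in one of the two time directions. By the same inequality, it keeps doubling in that direction until the stay ends. The stay has length at least $c\theta N_{k+1}-1$, so $\log b_n$ varies over it by at least $c'N_{k+1}$, for a constant $c'>0$. This contradicts \eqref{eq:contra} if $\delta=c'/3$, and proves Theorem~\ref{thm:crit}.

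\section{H\'enon maps of degree four}

We prove Corollary~\ref{cor:henon}. Write $g_a(x)=x^4+a_2x^2+a_1x+a_0$ and $p^*=(2,0,-4,0)$. The corresponding polynomial $g(x)=x^4-4x^2+2$ satisfies $g(2\cos t)=2\cos4t$. Its critical orbits are $0\mapsto2$ and $\pm\sqrt2\mapsto-2\mapsto2$. The points $2$ and $-1$ are fixed, with multipliers $16$ and $4$.

For $p$ near $p^*$, let $P_p$ be the fixed point of $H_p$ near $(-1,-1)$. It is a dissipative saddle when $b\ne0$. Its local invariant manifolds depend analytically on $p$, also across $b=0$. By Theorem~\ref{thm:2}, the real part of the corollary follows once we find parameters near $p^*$, with $b\ne0$, at which $P_p$ has four independently unfolded quadratic homoclinic tangencies.

\subsection{Unstable and stable arcs}

The inverse branch of $g$ that fixes $-1$ attracts all of $(-2,2)$ to $-1$. So, for any critical point $c$ and any $c'\in g^{-1}(c)$, there is a backward orbit $c,c',\dots$ that converges to $-1$ and meets no further critical point. It gives an arc $y=\phi(x,p)$ of $W^u(P_p)$ over a neighborhood of $c$, analytic in $(x,p)$, with $\phi(c,p^*)=c'$. Choose such arcs $\phi_1,\phi_2$ over $0$, with different values $c'_1\ne c'_2$. Choose $\phi_3,\phi_4$ over $\sqrt2$ and $-\sqrt2$.

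The preimage of a graph $x=\psi(y,p)$, $|y|\le3$, is given by $g_a(x)+by=\psi(x,p)$. Near a noncritical preimage it is again such a graph. Let $\psi_+$ be the local stable manifold of the fixed point near $(2,2)$, and let $\psi_-$ be its preimage near $x=-2$.

Pull back the local stable manifold of $P_p$ a total of $m$ times along the inverse branch of $g$ that fixes $2$. This gives arcs $\psi^m_+\subset W^s(P_p)$. Near $x=2$ the pull-back contracts bounded holomorphic graphs. Hence $\psi^m_+\to\psi_+$ with all derivatives in $(y,p)$, on a fixed neighborhood of $p^*$. The preimages $\psi^m_-$ of these arcs near $x=-2$ converge likewise to $\psi_-$.

\subsection{Independence}

Let $\Delta(\phi,\psi)(p)$ be the critical value, near the relevant $c$, of
\[
x\mapsto g_a(x)+b\phi(x,p)-\psi(x,p).
\]
It is the splitting function of a quadratic tangency between the image of the graph of $\phi$ and the graph of $\psi$. The map
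\[
D=\big(\Delta(\phi_1,\psi_+),\ \Delta(\phi_2,\psi_+),\ \Delta(\phi_3,\psi_-),\ \Delta(\phi_4,\psi_-)\big)
\]
vanishes at $p^*$. We claim that its derivative there is invertible.

The difference of the first two components has differential $(c'_1-c'_2)\,db$. So a vector in the kernel has $\dot b=0$, and is a variation $h$ of $g$ with $\deg h\le2$. The variations $\dot z_\pm$ of the fixed point $2$ and of its preimage $-2$ are
\[
\dot z_+=-h(2)/15,\qquad \dot z_-=(h(-2)-\dot z_+)/16.
\]
The kernel equations are $h(0)=\dot z_+$ and $h(\pm\sqrt2)=\dot z_-$. Thus $h$ is even, $h(0)=-h(2)/15$, and $h(\sqrt2)=h(2)/15$. It follows that
\[
h(2)=2h(\sqrt2)-h(0)=h(2)/5,
\]
and so $h=0$. This proves the claim.

Now replace the four stable arcs in $D$ by $\psi^m_+,\psi^{m+1}_+,\psi^m_-,\psi^m_-$. For large $m$, the new map has a nondegenerate zero, which tends to $p^*$ as $m\to\infty$. At this zero $b\ne0$, because for $b=0$ the first two components differ by the nonzero constant $\psi^{m+1}_+-\psi^m_+$. These are the required tangencies.

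\subsection{The Fatou component}

The parameters supplied by the proof of Theorem~\ref{thm:2} have a tangential chain. The proof of Lemma~\ref{lem:rect} applies without change in $\mathbb C^2$, with affine charts and complexified lines $E^{u,s}_k$. So $U$ has a connected complex neighborhood whose images are bounded and have diameters tending to zero.

This neighborhood lies in a component $\Omega$ of the interior of the set of points with bounded forward orbit. That is, $\Omega$ is a Fatou component, and the iterates form a normal family on it \cite{BS}. Every limit map is constant near $U$, and hence on $\Omega$. Therefore any two points of $\Omega$ have asymptotic orbits. By Lemma~\ref{lem:wander}, $H_p^m(\Omega)\cap\Omega=\emptyset$ for all $m\ge1$. This completes the proof of Corollary~\ref{cor:henon}.

\section{Higher dimensions}

We prove Theorem~\ref{thm:3}. Here local perturbations are available, and we start from an arc of tangencies, as in \cite{DN,MT}.

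\subsection{Preparation}

Let $P$ be the saddle. After smoothing $f$ and restoring the tangency by a local perturbation, we may assume that $f$ is $C^\infty$. It suffices to make perturbations that are small in $C^j$, for an arbitrary finite $j$.

By Theorem~\ref{thm:G} we may assume that $P$ has a tangency of order $j$. The signed distance from the curve $W^u(P)$ to the hypersurface $W^s(P)$ is then $O(|s|^{j+1})$, where $s$ is arc length. Cutting it off for $|s|\le\varepsilon$ is a perturbation of size $O(\varepsilon)$ in $C^j$, and it produces an arc in $W^u(P)\cap W^s(P)$. A further perturbation near one end creates a transverse homoclinic orbit and leaves a subarc $\gamma\subset W^u(P)\cap W^s(P)$ intact.

Let $\Lambda\ni P$ be a horseshoe in a small neighborhood of the closure of the transverse orbit. Its orbits spend nearly all their time near $P$. By sectional dissipativity there are $\lambda<1<\mu$ with $\lambda\mu<1$ such that
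\begin{equation}\label{eq:rates}
\|Df^n|E^s\|\le C\lambda^n,\qquad \|Df^n|E^u\|\le C\mu^n
\end{equation}
on $\Lambda$. After a slight increase of $\lambda$ and $\mu$, these bounds persist for nearby maps and for orbit segments near $\Lambda$.

Choose another periodic orbit $Q\subset\Lambda$. By a small perturbation near $Q$, away from the orbit of $\gamma$, we arrange that $P$ and $Q$ have no common exponent. Shrink $\gamma$ so that it has a neighborhood $W$ whose closure is disjoint from $\Lambda$ and from $f^n(\gamma)$ for all $n\ne0$. Pick points $q_k\in\gamma$ such that the balls $W_k$ of radius $c/k^2$ around them are disjoint and contained in $W$.

Finally, fix $\ell\in(\log\mu,-\log\lambda)$, and then $\beta>1$ such that
\begin{equation}\label{eq:beta}
\log\mu<(2-\beta)\ell,\qquad (2\beta-1)\ell<-\log\lambda.
\end{equation}
Put $t_k=\lfloor\beta^kT\rfloor$, with $T$ large.

\subsection{The chain}

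Consider the pseudo-orbit made of three pieces:
\begin{itemize}
\item the first $t_k$ iterates of $q_k$;
\item an orbit segment of $\Lambda$ that follows $P$, then $Q$, then $P$, each for $t_k+O(1)$ iterates;
\item the $t_k$ iterates that lead to $q_{k+1}$.
\end{itemize}
The bounded adjustments serve to match the phases along $P$. The two jumps have size $O(e^{-\kappa t_k})$. Apart from boundedly many steps at its ends, the pseudo-orbit stays near $\Lambda$. It is therefore shadowed, within $O(e^{-\kappa t_k})$, by an orbit segment $\zeta_k,\dots,f^{n_k}(\zeta_k)$ with $n_k=5t_k+O(1)$.

By \eqref{eq:rates}, these segments have splittings that satisfy {\bf UH}, with $\lambda_{k,n}=\lambda^n$ and $\mu_{k,n}\le C\mu^n$. They meet $W$ only at their end points. By the contraction of cones, $E^s_k$ is exponentially close in $t_k$ to $T_{q_k}W^s(P)$. Likewise $E^u_{k,n_k}$ is exponentially close to
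\[
T_{q_{k+1}}W^u(P)=T_{q_{k+1}}\gamma\subset T_{q_{k+1}}W^s(P).
\]
Hence there is a diffeomorphism $h$, equal to the identity outside $\bigcup_kW_k$, that for each $k$ sends $f^{n_k}(\zeta_k)$ to $\zeta_{k+1}$ and $E^u_{k,n_k}$ into $E^s_{k+1}$. For every $i$, its $C^i$ distance to the identity on $W_{k+1}$ is at most $C_ik^{2i}e^{-\kappa t_k}$. So $h$ is $C^\infty$, and it tends to the identity in the $C^\infty$ topology as $T\to\infty$.

For $h\circ f$ the segments satisfy {\bf UH} and {\bf EG}, and {\bf TR} holds with zero error. With $\rho_k=e^{-\ell n_k}$, condition {\bf CS} follows from \eqref{eq:beta}. The middle parts of the stays near $P$ and $Q$ verify hypothesis (b) of Theorem~\ref{thm:crit}. Thus $h\circ f$ has a totally irregular domain.

If $d=2$, we may omit the middle piece of the pseudo-orbit and use Theorem~\ref{thm:crit}(a) instead. Each segment then spends a bounded time outside any given neighborhood of the orbit of $P$. So, on the resulting domain, the time average of every continuous function converges to its mean over that orbit. This completes the proof of Theorem~\ref{thm:3}.

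\end{document}
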